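\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
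\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\aff}{\mathrm{aff}}

\title{The commuting scheme in pretty good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a field whose characteristic is zero or pretty good for $G$. We prove that the commuting schemes of $G$ and of its Lie algebra are normal and Cohen--Macaulay. This settles the conjecture of Artin and Hochster in the general form stated by Sempliner and Yang, who proved it in characteristic zero and, with two exceptions, above the Coxeter number. In particular, the scheme of pairs of commuting matrices is normal and Cohen--Macaulay over every field and over $\ZZ$. We show more strongly that all Koszul homology modules of the commutator equations in the Lie algebra are Cohen--Macaulay. In good characteristic at least $5$, we determine exactly which reductive Lie algebras have a normal commuting scheme.
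\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a field $k$ of characteristic $\ell$, with Lie algebra $\fg$. The equations $[x,y]=0$ and $gh=hg$ define the \emph{commuting schemes}
\[
\Comm_\fg\subseteq\fg\times\fg,\qquad \Comm_G\subseteq G\times G.
\]
The irreducibility of $\Comm_\fg$ is due to Motzkin--Taussky \cite{MT} for $\mathfrak{gl}_n$, to Richardson \cite{Ric} in characteristic zero, and to Levy \cite{Lev} under the standard hypotheses on $\ell$. Its scheme structure is the subject of the following conjecture. For $\mathfrak{gl}_n$ it is attributed to Artin and Hochster, and the general form is \cite[Conjecture 1.1]{SY}.

\begin{con}\label{con:main}
If $\ell$ is pretty good for $G$, then $\Comm_\fg$ is normal and Cohen--Macaulay.
\end{con}

Pretty good primes are recalled in Section \ref{sec:prelim}. Every prime is pretty good for $\GL_n$. For a simple group not of type $A$, pretty good means the same as good.

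In characteristic zero, Ginzburg \cite{Gin} proved that the normalization of the commuting variety is Cohen--Macaulay, and Li--Nadler--Yun \cite{LNY} proved that the ring of invariant functions is reduced. The strongest earlier result is the theorem of Sempliner--Yang \cite[Theorem 1.2]{SY}, obtained from the categorical local Langlands correspondence. It gives normality and Cohen--Macaulayness of both schemes when $\ell=0$, and when $\ell$ exceeds the Coxeter numbers of the simple factors, excluding $\ell=19$ for $E_7$ and $\ell=31$ for $E_8$. They note that expected results in local geometric Langlands would extend this to $\ell\nmid|W|$, where $W$ is the Weyl group. For $\GL_n$, both conditions require $\ell>n$. Goyal \cite{Goy} has since shown that the commuting scheme of $\fg_2$ is reduced and Cohen--Macaulay for $5\le\ell\le1000$ and for $\ell=2$. Proofs of cases of the conjecture were also announced in the preprints \cite{Cha} (characteristic zero) and \cite{SXY} ($\mathfrak{gl}_n$). The later paper \cite{SY} treats these cases as open, and we do not use either preprint.

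We prove the whole conjecture, together with its analogue for groups.

\begin{thm}[{Corollary \ref{cor:Lie} and Theorem \ref{thm:group}}]\label{thm:main}
Let $G$ be a connected reductive group over a field of characteristic $\ell$, where $\ell$ is zero or pretty good for $G$. Then $\Comm_\fg$ and $\Comm_G$ are normal and Cohen--Macaulay.
\end{thm}

It follows that, for generic $n\times n$ matrices $x$ and $y$, the ring $\ZZ[x_{ij},y_{ij}]/(xy-yx)$ is a normal Cohen--Macaulay domain whose reduction modulo every prime has the same properties (Corollary \ref{cor:Z}).

Our proof is an induction on the rank, and it proves a stronger statement, which appears to be new in characteristic zero as well. In the terminology of Huneke, the commuting ideal is strongly Cohen--Macaulay.

\begin{thm}[{Corollary \ref{cor:SCM}}]\label{thm:SCM}
Under the hypotheses of Theorem \ref{thm:main}, every homology module of the Koszul complex of $[-,-]\colon\fg\times\fg\to\fg$ is a maximal Cohen--Macaulay module on $\Comm_\fg$.
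\end{thm}

Here is an outline of the argument. Let $K_G$ be this Koszul complex, viewed as the structure sheaf of the derived commuting stack. For a parabolic subgroup $Q$ with Levi factor $L$, there is an induction functor $I_Q$ from the derived commuting stack of $L$ to that of $G$. It commutes with Grothendieck duality, and duality provides maps
\begin{equation}\label{eq:intro}
K_G\longrightarrow I_QK_L\longrightarrow K_G
\end{equation}
whose composite is generically multiplication by $[W:W_L]$. In Section \ref{sec:conn} we show that $I_QK_L$ has no cohomology in positive degrees, by comparing it with the Hochschild homology of a partial Grothendieck--Springer resolution. When $\ell\nmid|W|$, these facts for a Borel subgroup suffice to prove Theorem \ref{thm:SCM}.

When $\ell$ divides $|W|$, the composite \eqref{eq:intro} may vanish for every proper $Q$. For $G=\GL_n$ we get around this by working with higher Koszul homology. If $0<j<n$ and $L=\GL_j\times\GL_{n-j}$, we can insert a K\"unneth projector in the middle of \eqref{eq:intro} so that the composite on the $j$-th homology is generically the \emph{identity}, in every characteristic. Moreover, since the trace of a commutator vanishes, the coordinate ring of $\Comm_\fg$ is a direct summand of the first Koszul homology once equivariance is forgotten. Thus, modulo torsion, all the homology is controlled by smaller groups. A depth estimate then shows that there is no torsion. In the other types, a good prime is always prime to $[W:W_L]$ for some torus or Levi subgroup $L$ of type $A$, and we conclude by \eqref{eq:intro}.

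Several ingredients come from earlier work. Deducing Cohen--Macaulayness from a vanishing theorem and self-duality is the mechanism of \cite{Gin} and \cite{SY}, and our passage from Lie algebras to groups follows \cite[\S5]{SY}. The use of Hochschild homology and a tilting bundle to bound coherent Springer sheaves is due to Propp \cite{Pro} in characteristic zero, building on \cite{BCHN}. Our generator is constructed by the reflection functor method of Bezrukavnikov--Mirkovi\'c \cite{BM}, as developed in positive characteristic by Mautner--Riche \cite{MR1,MR2}. For $\GL_n$, the functor $I_Q$ is the Hall product of \cite{SV,PS}. The insertion of a projector imitates Higman's criterion for relative projectivity. We use neither a Langlands equivalence nor the main theorems of \cite{Gin} and \cite{SY}.

Some hypothesis on $\ell$ is necessary: by Roman \cite{Rom}, the commuting variety of $\mathfrak{pgl}_n$ is reducible when $\ell\mid n$. The next theorem gives the exact condition for good $\ell\geq5$, and hence for all groups when $\ell\geq7$.

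\begin{thm}[{Section \ref{sec:sharp}}]\label{thm:sharp}
Suppose that $\ell\geq5$ is good for $G$. Then $\Comm_\fg$ is normal if and only if $\ell\nmid|\pi_1(G_\der)|$. In that case it is also Cohen--Macaulay.
\end{thm}

\begin{rmk}
Theorem \ref{thm:sharp} covers $\mathfrak{sl}_n$ with $5\le\ell\mid n$, which lies outside Conjecture \ref{con:main}. The theorem fails for $\ell=3$; see Remark \ref{rmk:sl3}. We prove nothing about bad primes.
\end{rmk}

\subsection{Notation and conventions}
The properties in the theorems above descend along field extensions, so we take $k$ algebraically closed. Reductive groups are connected. We fix a maximal torus $T$ in a Borel subgroup $B\subseteq G$, with root system $\Phi$, and put $r=\dim T$. The roots of $B$ are the negative ones. Parabolic subgroups contain $B$, and their Levi factors contain $T$. A \emph{separable isogeny} is a central isogeny which is an isomorphism on Lie algebras.

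For a derived scheme or stack $X$, we write $\Coh(X)$ for its bounded derived category of coherent sheaves. Functors between such categories are derived. A complex is \emph{connective} if its cohomology vanishes in positive degrees, and $\cH_j=\cH^{-j}$. We abbreviate maximal Cohen--Macaulay to MCM, and count the zero sheaf as MCM.

\section{Preliminaries on reductive groups}\label{sec:prelim}

\subsection{Pretty good primes}
A prime $\ell$ is \emph{pretty good} for $G$ if $X^*(T)/\ZZ\Phi'$ and $X_*(T)/\ZZ\Phi'^\vee$ have no $\ell$-torsion for every subset $\Phi'\subseteq\Phi$. We also call $\ell=0$ good and pretty good. Herpel \cite{Her} shows that each of the following conditions is equivalent to $\ell$ being pretty good:
\begin{enumerate}
\item[(a)] $\ell$ is good, and $X^*(T)/\ZZ\Phi$ and $X_*(T)/\ZZ\Phi^\vee$ have no $\ell$-torsion;
\item[(b)] the centralizer of every closed subgroup scheme of $G$ is smooth.
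\end{enumerate}
In this case $d\alpha\neq0$ for every root $\alpha$, and $\ell$ is pretty good for every Levi subgroup.

\begin{defn}
We call $G$ \emph{basic} if it is a general linear group, or if it is simple, simply connected, not of type $A$, and $\ell$ is good for it.
\end{defn}

The next lemma is a variant of a reduction in \cite{Her}.

\begin{lemma}\label{lem:reduction}
If $\ell$ is pretty good for $G$, there are a torus $T'$, a product $G_1$ of basic groups, and separable isogenies $G\times T'\leftarrow G_2\to G_1$.
\end{lemma}
\begin{proof}
Let $\Lambda=\ZZ_{(\ell)}$, and let $I$ index the simple roots. The simple coroots and simple roots give maps
\[
\Lambda^I\xrightarrow{\ i\ }Y=X_*(T)\otimes\Lambda\xrightarrow{\ p\ }\Lambda^I
\]
whose composite is the Cartan matrix $A$. By (a), the map $i$ is split injective and $p$ is surjective. Write $Y=\Lambda^I\oplus N$ and $p=(A,f)$. The induced map $\bar f\colon N\to\operatorname{coker}A$ is then onto. Let $G_1$ be a product of basic groups with the same Dynkin diagram, and define $Y_1,N_1,f_1$ similarly.

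As in Schanuel's lemma, both $(\bar f,0)$ and $(0,\bar f_1)$ can be carried to $(\bar f,\bar f_1)$ by automorphisms of $N\oplus N_1$. After multiplying $G$ and $G_1$ by tori, we may therefore assume $N=N_1$ and $\bar f=\bar f_1$. Then $f-f_1=Ah$ for some $h\colon N\to\Lambda^I$, and $(a,n)\mapsto(a+hn,n)$ identifies $Y$ with $Y_1$ compatibly with roots and coroots. The intersection of the two cocharacter lattices contains the coroots, and has finite index prime to $\ell$ in each. It defines the root datum of $G_2$.
\end{proof}

Basic groups and their Levi subgroups satisfy the standard hypotheses of \cite[\S2.9]{Jan}. We collect the results about them that we need. Put $R=\cO(\ft)$, and let $\partial_s$ and $\partial_w$ denote the Demazure operators on $R$.

\begin{thm}\label{thm:known}
Let $G$ be a Levi subgroup of a basic group, possibly the whole group.
\begin{enumerate}
\item The Lie algebra $\fg$ has a non-degenerate $G$-invariant bilinear form \cite[\S2.9]{Jan}.
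\item The scheme $\Comm_\fg$ is irreducible of dimension $\dim G+r$, and $G\cdot\ft^2$ is dense in it \cite{Ric,Lev}.
\item For dominant $\lambda$, one has $H^{>0}(T^*(G/B),\cO(\lambda))=0$. The map $\cO(\fg)\to\Gamma(T^*(G/B),\cO)$ is surjective. See \cite{KLT} and \cite[\S\S5.2--5.3]{BK}, and \cite{Bro} for $\ell=0$.
\item Restriction gives $\cO(\fg)^G\simeq R^W$ \cite[\S7.12]{Jan}. The ring $R$ is free of rank $|W|$ over $R^W$, and for the longest element $w_0$ the $R^W$-valued pairing $(f,h)\mapsto\partial_{w_0}(fh)$ is perfect \cite{Dem}.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:smooth}
Let $\ell$ be pretty good for $G$. If the joint centralizer $\fg_{x,y}$ of a commuting pair has dimension at most $r$, then $\Comm_\fg$ is smooth at $(x,y)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:reduction} we may take $G$ to be a product of basic groups. The invariant form identifies the dual of the cokernel of $(a,b)\mapsto[a,y]+[x,b]$ with $\fg_{x,y}$. Hence the tangent space has dimension $\dim G+\dim\fg_{x,y}$. Now use Theorem \ref{thm:known}(2).
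\end{proof}

\subsection{Grothendieck--Springer resolutions and quasi-logarithms}
In this subsection $G$ is basic. For a parabolic subgroup $Q$ with Levi factor $L$, put $\tg_Q=G\times^Q\fq$ and $\tg=\tg_B$. Let $\pi_Q\colon\tg\to\tg_Q$ be the natural proper map. These varieties are smooth of dimension $\dim G$, and have trivial canonical bundles because $\det\fg$ is trivial. Hence
\begin{equation}\label{eq:shriek}
\pi_Q^!\simeq\pi_Q^*.
\end{equation}

\begin{lemma}\label{lem:GS}
We have $H^{>0}(\tg,\cO(\lambda))=0$ for dominant $\lambda$, and $\pi_{Q*}\cO_{\tg}\simeq\cO_{\tg_Q}\otimes_{R^{W_L}}R$.
\end{lemma}
\begin{proof}
The map $\tg\to\ft$ is smooth, with zero fiber $T^*(G/B)$. The vanishing thus follows from Theorem \ref{thm:known}(3) and the graded Nakayama lemma. The same argument for $L$ shows that $R\Gamma(\widetilde\fl,\cO)$ lies in degree zero and is a quotient of $\cO(\fl)\otimes_{R^{W_L}}R$. The latter is free over $\cO(\fl)$ of rank $|W_L|$, which is the generic degree of $\widetilde\fl\to\fl$. So the quotient map is an isomorphism. Finally, $\pi_Q$ is the base change of $\widetilde\fl/L\to\fl/L$ along the smooth map $\tg_Q\to\fl/L$.
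\end{proof}

A basic group has a \emph{quasi-logarithm}, that is, a $G$-equivariant map $\lg\colon G\to\fg$ with $\lg(1)=0$ whose differential at $1$ is the identity. For $\GL_n$ take $g-1$. In the other cases, choose a representation $\rho$ with non-degenerate trace form \cite[I.5.3]{SS}, and project $\rho(g)-1$ orthogonally to $\fg$ \cite[\S9.3]{BaR}. Describing $Q$ and $\fq$ by limits along a cocharacter shows that $\lg(Q)\subseteq\fq$.

Let $D_g\in\End(\fg)$ be the differential of $\lg$ at $g$, in the right trivialization. It preserves $\fq$ when $g\in Q$. Differentiating the equivariance of $\lg$ gives
\begin{equation}\label{eq:log}
D_g(x-\Ad_gx)=[x,\lg(g)].
\end{equation}

\section{The parabolic induction functor}\label{sec:ind}

Throughout this section, $G$ is a Levi subgroup of a basic group.

\subsection{The derived commuting stack}
For a smooth affine group $H$, let $Z_H$ be the derived zero fiber of the bracket $\fh\times\fh\to\fh$, and put $\cZ_H=Z_H/H$. Its structure sheaf $K_H$ is the Koszul complex $\cO(\fh\times\fh)\otimes\bigwedge^\bullet\fh^*$. The heart of $\Coh(\cZ_H)$ is the category of equivariant coherent sheaves on $\Comm_\fh$.

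\begin{lemma}\label{lem:etale}
Let $H'\subseteq H$ be a smooth subgroup. The map $\cZ_{H'}\to\cZ_H$ is \'etale at $(x,y)$ if $(0,0)$ is not a joint eigenvalue of $(\ad x,\ad y)$ on $\fh/\fh'$.
\end{lemma}
\begin{proof}
The tangent complex of $\cZ_H$ at $(x,y)$ is the Koszul complex $\fh\to\fh^2\to\fh$ of $(\ad x,\ad y)$. The corresponding complex for $\fh/\fh'$ is acyclic by hypothesis.
\end{proof}

Since $\det\fg$ is trivial, $K_G$ is a dualizing complex. We normalize the duality on $\Coh(\cZ_G)$ by
\[
\DD M=R\mathcal{H}om(M,K_G)[-r].
\]
On underlying complexes over $S=\cO(\fg\times\fg)$, this is $R\Hom_S(M,S)[\dim G-r]$. Note that $\dim G-r$ is the codimension of $\Comm_\fg$.

\begin{lemma}\label{lem:MCM}
\begin{enumerate}
\item If $M$ and $\DD M$ are connective, then $M$ is an MCM sheaf in degree zero.
\item We have $\cH_j(K_G)=0$ for $j>r$. If all the $\cH_j(K_G)$ are MCM, then $\DD\cH_j(K_G)\simeq\cH_{r-j}(K_G)$.
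\end{enumerate}
\end{lemma}
\begin{proof}
The functor $\DD$ takes connective objects to objects in non-negative degrees, and a sheaf is MCM exactly when its dual is a sheaf. Together with $\DD^2\simeq\mathrm{id}$, this gives (1). Together with $\DD K_G\simeq K_G[-r]$, it gives (2).
\end{proof}

\begin{defn}
For a parabolic subgroup $Q$ with Levi factor $L$, consider the maps $\cZ_L\xleftarrow{a}\cZ_Q\xrightarrow{b}\cZ_G$. We put
\[
I_Q=b_*a^*,\qquad \Spr_Q=I_QK_L=b_*K_Q.
\]
In particular, $\Spr_G=K_G$.
\end{defn}

\begin{prop}\label{prop:ind}
\begin{enumerate}
\item The functor $I_Q$ maps $\Coh(\cZ_L)$ to $\Coh(\cZ_G)$. Moreover, $b^!K_G\simeq K_Q$ and $\DD I_Q\simeq I_Q\DD$.
\item If $Q'\subseteq Q$ is parabolic, then $I_Q\Spr_{Q'\cap L}\simeq\Spr_{Q'}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The dg algebra $K_Q$ is obtained from $K_L$ by adjoining finitely many polynomial and exterior variables. So $a$ has finite Tor-dimension, and $a^*$ preserves $\Coh$ and commutes with $R\mathcal{H}om(-,\cO)$.

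The map $b$ is the quotient by $G$ of the projective morphism $G\times^QZ_Q\to Z_G$. The source of this morphism is the derived zero locus of a section of the bundle with fiber $\fq$ on $G\times^Q(\fq\times\fq)$. Its dualizing complex is therefore the line bundle attached to
\[
\det(\fg/\fq)^{-1}\otimes\det(\fq)^{-2}\otimes\det(\fq)=\det(\fg)^{-1},
\]
shifted by $\dim G$. This is the equivariantly trivial bundle, with the same shift as for $Z_G$. Thus $b^!K_G\simeq K_Q$. Grothendieck duality finishes the proof, since $L$ and $G$ have the same rank.

(2) The map $Q\to L$ is smooth and surjective, and $Q'$ is the preimage of $Q'\cap L$. Hence $\cZ_{Q'}$ is the derived fiber product of $\cZ_Q$ and $\cZ_{Q'\cap L}$ over $\cZ_L$. Apply base change.
\end{proof}

The unit and the Grothendieck trace of $b$ now give maps
\begin{equation}\label{eq:transfer}
K_G\xrightarrow{\ \eta\ }\Spr_Q\xrightarrow{\ \tau\ }K_G.
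\end{equation}

\subsection{The transfer on the regular locus}
Let $(\ft^2)^\reg$ be the set of pairs $(x,y)\in\ft^2$ with $(d\alpha(x),d\alpha(y))\neq(0,0)$ for all roots $\alpha$ of $G$. Its complement has codimension at least two. Let $Z_T^\reg\subseteq Z_T$ be the corresponding open derived subscheme. The differential of $K_T$ is zero, so $\cH_j(K_T)=\cO\otimes\bigwedge^j\ft^*$.

\begin{lemma}\label{lem:open}
For $H\in\{L,Q,G\}$, the map $Z_T^\reg/N_H(T)\to\cZ_H$ is an open immersion. Its images $U_H$ satisfy $b^{-1}(U_G)=U_Q$ and $a\colon U_Q\xrightarrow{\sim}U_L$. The substack $U_G$ is dense.
\end{lemma}
\begin{proof}
The map $H\times^{N_H(T)}Z_T^\reg\to Z_H$ is \'etale by Lemma \ref{lem:etale}. It is injective on points, because $T$ is the identity component of the stabilizer of any point of $(\ft^2)^\reg$. So it is an open immersion.

Suppose that a pair in $\fq^2$ is $G$-conjugate into $(\ft^2)^\reg$. A general linear combination of its two entries is a regular semisimple element of $\fg$ lying in $\fq$, and so is $Q$-conjugate into $\ft$. After this conjugation its centralizer is $\ft$, which must contain the pair. Hence $b^{-1}(U_G)=U_Q$. The last two assertions follow from $N_Q(T)=N_L(T)$ and Theorem \ref{thm:known}(2).
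\end{proof}

\begin{lemma}\label{lem:transfer}
Suppose that $I_Q\cH_j(K_L)$ lies in degree zero for all $j$, so that $\cH_j(\Spr_Q)\simeq I_Q\cH_j(K_L)$. After multiplying $\tau$ by a non-zero scalar, the following holds. Let $e$ be an endomorphism of $\cH_j(K_L)$ whose pullback to $(\ft^2)^\reg$ is $1\otimes\epsilon$, with $\epsilon\in\End_{W_L}(\bigwedge^j\ft^*)$. Then the endomorphism $\cH_j(\tau)\circ I_Q(e)\circ\cH_j(\eta)$ of $\cH_j(K_G)$ pulls back to
\[
1\otimes\sum_{w\in W/W_L}w\epsilon w^{-1}.
\]
\end{lemma}
\begin{proof}
Over $U_G$, the map $b$ is the finite \'etale cover $Z_T^\reg/N_L(T)\to Z_T^\reg/N_G(T)$. There we have a canonical isomorphism $b^!\simeq b^*$, under which the Grothendieck trace is the sum over the sheets. Our isomorphism $K_Q\simeq b^!K_G$ differs from the canonical one by an automorphism of the structure sheaf of $U_Q$. This automorphism acts on homology sheaves by an invertible function on $(\ft^2)^\reg$. Such a function is constant, and we rescale it to $1$.

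Local sections of $\cH_j(K_G)$ on $U_G$ are $W$-invariant sections $f$ of $\cO\otimes\bigwedge^j\ft^*$. The map $\eta$ includes them among the $W_L$-invariant sections. The composite thus sends $f$ to $\sum_ww(\epsilon f)=\sum_w(w\epsilon w^{-1})f$.
\end{proof}

\section{Connectivity}\label{sec:conn}

In this section $G$ is basic. Our aim is the following vanishing theorem.

\begin{thm}\label{thm:conn}
For every parabolic subgroup $Q$, the complex $\Spr_Q$ is connective.
\end{thm}

\subsection{Reflection functors}
Let $W_\aff=W\ltimes X^*(T)$ be the extended affine Weyl group, and let $\Omega$ be its subgroup of elements of length zero. Its braid group is generated by elements $\sT_w$ for $w\in W_\aff$, with $\sT_v\sT_w=\sT_{vw}$ whenever lengths add.

For a finite simple reflection $s$, let $\pi_s\colon\tg\to\tg_s$ be the map $\pi_Q$ for the associated minimal parabolic subgroup. Let $Y_s\subseteq\tg\times_{\tg_s}\tg$ be the closure of the locus where the two Borel subgroups are distinct, with projections $p_1,p_2$ to $\tg$. We use the following theorem of Bezrukavnikov--Riche \cite[Theorem 1.6.1]{BR}; see \cite[\S\S2.1--2.2]{MR1} for the extension to groups such as $\GL_n$.

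\begin{thm}\label{thm:braid}
The braid group of $W_\aff$ acts on $\Coh(\tg)$, up to isomorphism of functors, in such a way that $\sT_s=p_{2*}p_1^*$ for each finite simple reflection $s$, and $\sT_{t_\lambda}=\cO(\lambda)\otimes-$ for the translation $t_\lambda$ by each dominant weight $\lambda$.
\end{thm}

For finite $s$, put $\Xi_s=\pi_s^*\pi_{s*}$. If $s_0$ is the affine simple reflection, then $\sT_{s_0}=\beta\sT_s\beta^{-1}$ for some finite $s$ and some braid $\beta$. Indeed, either $\Omega$ moves the affine node, or that node is joined to a finite one by a simple edge. We fix such a pair and put $\Xi_{s_0}=\beta\Xi_s\beta^{-1}$.

\begin{lemma}\label{lem:Xi}
For every simple reflection $s$, the functor $\Xi_s$ is self-adjoint, $\Xi_s\sT_s\simeq\Xi_s$, and there are exact triangles
\[
F\to\Xi_sF\to\sT_sF\qquad(F\in\Coh(\tg)).
\]
If $s$ is finite, then also $\sT_s\cO\simeq\cO$ and $R\Gamma\circ\sT_s\simeq R\Gamma$.
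\end{lemma}
\begin{proof}
We may assume that $s=s_\alpha$ is finite. Self-adjointness follows from \eqref{eq:shriek}.

The scheme $\tg\times_{\tg_s}\tg$ is a divisor in a $\mathbb{P}^1$-bundle over $\tg$. Let $x\in\mathfrak b$ have $\ft$-component $h$ and $\fg_{-\alpha}$-coordinate $c$. A calculation in semisimple rank one shows that, in suitable homogeneous coordinates on the fiber over $x$, the divisor has equation
\[
z_1\,(z_0\,d\alpha(h)+z_1c)=0.
\]
Thus the fiber product has the expected dimension, and its structure sheaf is the kernel of $\Xi_s$. It is the reduced union of the diagonal and $Y_s$. These meet in the divisor of the global function $d\alpha(h)$ on the diagonal. So the ideal of $Y_s$ in the fiber product is isomorphic to the structure sheaf of the diagonal, which gives the triangles.

The equation also shows that each $p_i$ is the blow-up of the smooth subvariety $d\alpha(h)=c=0$. Hence $p_{i*}\cO\simeq\cO$. This gives $\sT_s\cO\simeq\cO$ and, since $\pi_sp_1=\pi_sp_2$, also $\pi_{s*}\sT_s\simeq\pi_{s*}$. The remaining assertions follow.
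\end{proof}

Let $\mathcal{T}$ be the collection of all objects $\Xi_{s_1}\cdots\Xi_{s_m}\sT_\omega\cO$, where $m\geq0$, the $s_i$ are simple reflections of $W_\aff$, and $\omega\in\Omega$.

\begin{prop}\label{prop:silting}
The complex $R\Hom(E,E')$ is connective for all $E,E'\in\mathcal T$. Some finite direct sum of objects of $\mathcal T$ generates $D_{\mathrm{qc}}(\tg)$.
\end{prop}
\begin{proof}
Let $\mathcal{C}$ be the closure under extensions of the objects $\sT_w\cO$ for $w\in W_\aff$. It is stable under $\sT_\omega$ for $\omega\in\Omega$. It is also stable under each $\Xi_s$. Indeed, if $sw>w$, then $\Xi_s\sT_w\cO$ is an extension of $\sT_{sw}\cO$ by $\sT_w\cO$. If $sw<w$, then $\Xi_s\sT_w\cO\simeq\Xi_s\sT_{sw}\cO$, and we are in the first case.

Every $w$ lies in $Wt_\lambda W$ for some dominant $\lambda$. Then $\sT_w=\beta\sT_{t_\lambda}\beta'$, where $\beta$ and $\beta'$ are products of elements $\sT_s^{\pm1}$ with $s$ finite. By Lemma \ref{lem:Xi},
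\[
R\Gamma(\sT_w\cO)\simeq R\Gamma(\cO(\lambda)),
\]
which is connective by Lemma \ref{lem:GS}. So $R\Gamma$ is connective on $\mathcal C$. By self-adjointness,
\[
R\Hom(\Xi_{s_1}\cdots\Xi_{s_m}\sT_\omega\cO,E')\simeq R\Gamma(\sT_{\omega^{-1}}\Xi_{s_m}\cdots\Xi_{s_1}E').
\]
The argument of $R\Gamma$ lies in $\mathcal C$, which proves the first assertion.

The triangulated category generated by $\mathcal T$ is stable under the $\Xi_s$, hence under the $\sT_s$. It therefore contains every $\sT_w\cO$, and in particular all positive powers of an ample line bundle. Finitely many of these powers generate $D_{\mathrm{qc}}(\tg)$.
\end{proof}

\begin{cor}\label{cor:generator}
The category $D_{\mathrm{qc}}(\tg_Q)$ has a compact generator whose dg algebra of endomorphisms is connective.
\end{cor}
\begin{proof}
Let $E$ be the direct sum in Proposition \ref{prop:silting}. The complex $\pi_{Q*}E$ is perfect, since $\tg_Q$ is smooth. It is a generator by \eqref{eq:shriek}, because $\pi_Q^*$ is conservative by Lemma \ref{lem:GS}. Moreover,
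\[
R\End(\pi_{Q*}E)\simeq R\Hom(E,\pi_Q^*\pi_{Q*}E).
\]
By Proposition \ref{prop:split} in the appendix, $\pi_Q^*\pi_{Q*}E$ is a direct summand of a finite direct sum of objects of $\mathcal T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conn}}
Write $\cL X=X\times^L_{X\times X}X$ for the derived loop space of $X$. Suppose that $X$ is a smooth variety with a compact generator whose endomorphism dg algebra is $A$. Morita invariance of Hochschild homology \cite{Kel} gives
\[
R\Gamma(\cL X,\cO)\simeq A\otimes^L_{A\otimes A^{\mathrm{op}}}A,
\]
and this is connective if $A$ is. Hence $R\Gamma(\cL\tg_Q,\cO)$ is connective by Corollary \ref{cor:generator}. We now relate this complex to $\Spr_Q$.

Let $F$ be the derived zero locus of the section $(x,g)\mapsto x-\Ad_gx$ of the bundle with fiber $\fq$ on $G\times^Q(\fq\times Q)$. Let $\mathcal F$ be the pushforward of $\cO_F$ to $\fg\times G$. We have
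\[
F/G=\cL(\fq/Q)=\cL(\tg_Q/G)
\]
over $\cL(\mathrm{pt}/G)=G/G$. Loop spaces commute with fiber products, so the derived fiber of $F$ over $1\in G$ is $\cL\tg_Q$. By base change, the derived restriction of $\mathcal F$ to $\fg\times\{1\}$ is connective.

Let $G'\subseteq G$ be the open set where $\lg$ is \'etale. The map
\[
G\times^Q(Q\cap G')\longrightarrow G'\times_\fg\tg_Q
\]
induced by $\lg$ is a closed immersion of smooth schemes of the same dimension. Its image is therefore open and closed. The complement of the image is proper over $G'$ and has empty fiber over $1$. After shrinking $G'$ to a smaller invariant neighborhood of $1$, the map is thus an isomorphism.

By \eqref{eq:log}, the bundle automorphism $D_g$ carries the section defining $F$ to the section $[x,\lg(g)]$. So $\mathcal F|_{\fg\times G'}$ is the pullback of $\Spr_Q$ along the \'etale map $\mathrm{id}\times\lg$. It follows that the derived restriction of $\Spr_Q$ to $\fg\times\{0\}$ is connective.

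Finally, $\Spr_Q$ is a bounded complex with finitely generated cohomology, graded by the degree in the second variable. By the graded Nakayama lemma, its top non-zero cohomology module has non-zero restriction to $\fg\times\{0\}$. Hence $\Spr_Q$ is connective. \qed

\section{Cohen--Macaulayness}\label{sec:CM}

\subsection{Universally connective objects}
We do not know that $I_Q$ preserves connective objects, so we build a stronger condition into the induction. Let $G$ be a Levi subgroup of a basic group.

\begin{defn}
A \emph{test functor} is an exact functor $\Psi\colon\Coh(\cZ_G)\to\mathbf C$, where $\mathbf C$ is a triangulated category with a bounded $t$-structure, such that $\Psi(\Spr_Q)\in\mathbf C^{\le0}$ for all parabolic subgroups $Q$, including $G$. An object $M$ is \emph{universally connective} if $\Psi(M)\in\mathbf C^{\le0}$ for every test functor $\Psi$. We write $\sP(G)$ for the statement that every $\cH_j(K_G)$ is MCM and universally connective.
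\end{defn}

Direct sums and direct summands of universally connective objects are universally connective. If $G$ is basic, the identity is a test functor by Theorem \ref{thm:conn}.

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item If $G_1$ and $G_2$ are products of general linear groups satisfying $\sP$, then $\sP(G_1\times G_2)$ holds.
\item If $G\to G'$ is a separable isogeny, then $\sP(G')$ implies $\sP(G)$.
\item Let $G$ be basic, and let $Q$ have a Levi factor $L$ satisfying $\sP(L)$. Then each $I_Q\cH_j(K_L)$ is a universally connective MCM sheaf in degree zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $M_1$ and $M_2$ be universally connective, and let $\Psi$ be a test functor for the product. We have $\Spr_{Q_1\times Q_2}=\Spr_{Q_1}\boxtimes\Spr_{Q_2}$. So $\Psi(-\boxtimes\Spr_{Q_2})$ is a test functor for each $Q_2$, and therefore $\Psi(M_1\boxtimes-)$ is a test functor. Thus $M_1\boxtimes M_2$ is universally connective. External products of MCM sheaves are MCM, and the K\"unneth formula gives the result.

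(2) We have $Z_G=Z_{G'}$. Pullback along $\cZ_G\to\cZ_{G'}$ does not change underlying complexes, and matches the objects $\Spr_Q$.

(3) If $\Psi$ is a test functor for $G$, then $\Psi\circ I_Q$ is one for $L$, by Proposition \ref{prop:ind}(2). So $I_Q\cH_j(K_L)$ is universally connective, and in particular connective. By Proposition \ref{prop:ind}(1) and Lemma \ref{lem:MCM}(2), its dual is $I_Q\cH_{r-j}(K_L)$, which is connective for the same reason. Apply Lemma \ref{lem:MCM}(1).
\end{proof}

\subsection{General linear groups}
We need one dimension estimate. It uses the stratification by Jordan type found in \cite{Bar,Pre}. Call a commuting pair of matrices \emph{cyclic} if it makes $k^n$ a cyclic module over the polynomial ring in two variables. This is an open condition.

\begin{lemma}\label{lem:codim}
The non-cyclic pairs $(x,y)\in\Comm_{\mathfrak{gl}_n}$ in which each of $x$ and $y$ has a single eigenvalue form a closed subset of codimension at least $n+1$.
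\end{lemma}
\begin{proof}
The commuting scheme has dimension $n^2+n$. Subtracting scalars, we must show that non-cyclic nilpotent pairs form a set of dimension at most $n^2-3$.

Let $x$ be nilpotent of Jordan type $\mu$, with $m$ blocks. The quotient of its centralizer algebra by the Jacobson radical is a product of matrix algebras whose sizes add up to $m$. So the nilpotent elements of the centralizer form an irreducible subset of codimension $m$. The nilpotent commuting pairs with $x$ of type $\mu$ therefore form an irreducible set of dimension $n^2-m$.

This suffices when $m\geq3$. When $m=1$, every pair is cyclic. When $m=2$, the set contains a cyclic pair, namely the one given by the monomial ideal with diagram $\mu$. Its non-cyclic locus therefore has dimension at most $n^2-3$.
\end{proof}

\begin{thm}\label{thm:GL}
The statement $\sP(\GL_n)$ holds for all $n\geq1$, in every characteristic.
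\end{thm}
\begin{proof}
We use induction on $n$. Write $K=K_{\GL_n}$, $H_j=\cH_j(K)$ and $C=\Comm_{\mathfrak{gl}_n}$. For a coherent sheaf $M$ on $C$, let $M^{\mathrm{tor}}$ be the subsheaf of sections vanishing at the generic point, and put $\overline M=M/M^{\mathrm{tor}}$. If $M$ is MCM, then $M^{\mathrm{tor}}=0$.

The trace form $\theta\in\mathfrak{gl}_n^*$ is an invariant cycle of homological degree one in $K$, since $\operatorname{tr}[x,y]=0$. Let $K'$ be the Koszul complex on the $n^2-1$ entries of $[x,y]$ other than the last diagonal one, and let $H'_j$ be its homology. Forgetting equivariance, we have $K=K'\otimes\bigwedge[\theta]$. Consequently
\begin{equation}\label{eq:split}
H_j\simeq H'_j\oplus H'_{j-1},
\end{equation}
and $H'_j=0$ for $j\geq n$. Moreover, the sequence of equivariant sheaves
\begin{equation}\label{eq:theta}
0\to H_0\xrightarrow{\theta}H_1\xrightarrow{\theta}\cdots\xrightarrow{\theta}H_n\to0
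\end{equation}
is exact. If $n=1$, then $H_0$ and $H_1$ are free, and we go directly to Step 3. In Steps 1 and 2 we assume $n\geq2$.

\smallskip\noindent\emph{Step 1: for $0<j<n$, the sheaf $\overline H_j$ is MCM and universally connective.}
Let $Q$ have Levi factor $L=\GL_j\times\GL_{n-j}$. By induction and Lemma \ref{lem:formal}(1), $\sP(L)$ holds. So Lemmas \ref{lem:formal}(3) and \ref{lem:transfer} apply.

Let $e$ be the K\"unneth projector of $\cH_j(K_L)$ onto
\[
\cH_j(K_{\GL_j})\boxtimes\cH_0(K_{\GL_{n-j}}).
\]
Let $\theta_1,\dots,\theta_n$ be the standard basis of $\ft^*$. On $(\ft^2)^\reg$ we have $e=1\otimes\epsilon$, where $\epsilon$ fixes $\theta_1\wedge\dots\wedge\theta_j$ and kills the other monomials in $\bigwedge^j\ft^*$. The cosets in $W/W_L$ correspond bijectively to these monomials, so
\[
\sum_{w\in W/W_L}w\epsilon w^{-1}=\mathrm{id}.
\]
By Lemma \ref{lem:transfer}, the composite
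\[
H_j\xrightarrow{\ \eta\ }I_Q\cH_j(K_L)\xrightarrow{\ \tau\circ I_Q(e)\ }H_j
\]
is the identity on a dense open set. The middle term is MCM, so the first map factors through $\overline H_j$. The induced endomorphism of $\overline H_j$ is generically the identity, hence is the identity. Thus $\overline H_j$ is an equivariant direct summand of $I_Q\cH_j(K_L)$, which proves the claim.

By \eqref{eq:split}, the module $\overline{H'_0}$ is a summand of $\overline H_1$, and $\overline{H'_j}$ is a summand of $\overline H_j$ for $0<j<n$. So \emph{all} the modules $\overline{H'_j}$ are MCM.

\smallskip\noindent\emph{Step 2: there is no torsion.}
Suppose that $x$ or $y$ has two distinct eigenvalues. Decomposing into generalized eigenspaces, we may conjugate $(x,y)$ into a proper Levi subalgebra $\fl$ at a point where $\cZ_L\to\cZ_{\GL_n}$ is \'etale (Lemma \ref{lem:etale}). By induction, the $H_j$ are MCM near $(x,y)$.

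Suppose instead that $(x,y)$ is cyclic. Its centralizer then has dimension $n$, so $C$ is smooth there by Lemma \ref{lem:smooth}. The ideal of $C$ is locally generated by a regular sequence, and the $H_j$ are locally free on $C$.

By Lemma \ref{lem:codim}, the support of $\bigoplus_j(H'_j)^{\mathrm{tor}}$ therefore has codimension at least $n+1$ in $C$. Assume that it is non-empty. Localize the polynomial ring $S$ at a minimal prime $\fp$ of this support, and let $c\geq n+1$ be the dimension of $C$ at $\fp$. The ring $S_\fp$ is regular of dimension $c+n^2-n$, and $K'_\fp$ is a complex of free modules in degrees $[1-n^2,0]$. Hence
\begin{equation}\label{eq:depth}
H^i_\fp(K'_\fp)=0\qquad\text{for } i<c-n+1,
\end{equation}
and in particular for $i\le0$.

Consider the local cohomology spectral sequence
\[
E_2^{i,-j}=H^i_\fp(H'_{j,\fp})\Longrightarrow H^{i-j}_\fp(K'_\fp).
\]
The torsion modules have finite length at $\fp$, and the $\overline{H'_j}$ are MCM. So only the columns $i=0$ and $i=c$ can be non-zero, and $E_2^{0,-j}=(H'_j)^{\mathrm{tor}}_\fp$. The only possible differential from this term has target $H^c_\fp(H'_{j+c-1,\fp})$. This target vanishes, because $j+c-1\geq n$. Some non-zero term therefore survives in total degree $-j\le0$, contradicting \eqref{eq:depth}.

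Thus every $H'_j$ is MCM. By \eqref{eq:split}, so is every $H_j$. By Step 1, $H_j$ is universally connective for $0<j<n$.

\smallskip\noindent\emph{Step 3: $H_0$ and $H_n$ are universally connective.}
Fix a test functor $\Psi$. Let $d_j$ be the least integer $d\geq0$ with $\Psi(H_j)\in\mathbf C^{\le d}$. It exists because the $t$-structure is bounded, and we know that $d_j=0$ for $0<j<n$.

The truncations of $K$ express $H_0$ as an iterated extension of $K$ and the objects $H_j[j+1]$ for $1\le j\le n$. Since $\Psi(K)\in\mathbf C^{\le0}$, we get
\[
d_0\le\max(0,d_n-n-1).
\]
The sequence \eqref{eq:theta} expresses $H_n$ as an iterated extension of the objects $H_j[n-1-j]$ for $0\le j<n$. Hence $d_n\le d_0$. The two inequalities force $d_0=d_n=0$.
\end{proof}

\subsection{The other simple types}

\begin{lemma}\label{lem:Levi}
Let $G$ be basic and not a general linear group. Then $G$ has a Levi subgroup $L$ such that $[W:W_L]$ is non-zero in $k$ and $L$ admits a separable isogeny onto a product of general linear groups.
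\end{lemma}
\begin{proof}
If $|W|$ is non-zero in $k$, take $L=T$. Otherwise, in types $B_r$, $C_r$ and $D_r$, take $L$ of type $A_{r-1}$. The index is then a power of $2$, and $\ell$ is odd. In the exceptional types, the good primes dividing $|W|$ are $5$ for $E_6$, $5$ and $7$ for $E_7$, and $7$ for $E_8$. Each divides $|W|$ exactly once, and we take $L$ of type $A_{\ell-1}$.

In all these cases $L_\der\simeq\SL_m$ with $2\le m\le r$, and $X^*(L)$ has rank $r-m+1\geq1$. Extend the standard representation of $\SL_m$ to a representation $V$ of $L$, with highest weight $\varpi$. If $\alpha_1,\dots,\alpha_{m-1}$ are the simple roots of $L$, then
\[
\det V=m\varpi-\sum_{i=1}^{m-1}(m-i)\alpha_i.
\]
If $\ell\mid m$, this character is non-zero modulo $\ell$, because the simple roots are linearly independent modulo $\ell$. If $\ell\nmid m$, we can make it non-zero modulo $\ell$ by twisting $V$ by a character. Choose characters $\chi_1,\dots,\chi_{r-m}$ completing $\det V$ to a basis of $X^*(L)/\ell$. The resulting map $L\to\GL_m\times\GL_1^{r-m}$ is an isomorphism on derived groups and a separable isogeny on abelianizations. It is therefore a separable isogeny.
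\end{proof}

\begin{thm}\label{thm:basic}
The statement $\sP(G)$ holds for every basic group $G$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:GL}, we may assume that $G$ is as in Lemma \ref{lem:Levi}. Let $L$ be the Levi subgroup found there, and let $Q$ be the corresponding parabolic subgroup. Then $\sP(L)$ holds by Theorem \ref{thm:GL} and Lemma \ref{lem:formal}(1),(2).

The endomorphism $\tau\eta$ of $K_G$ acts on homology sheaves as multiplication by a function on $\Comm_\fg$. By Lemma \ref{lem:transfer} with $e=\mathrm{id}$, this function equals $[W:W_L]$ on a dense open set. It thus differs from a non-zero constant by a nilpotent function, and is a unit. So $\cH_j(K_G)$ is a direct summand of $I_Q\cH_j(K_L)$, and Lemma \ref{lem:formal}(3) applies.
\end{proof}

\begin{cor}\label{cor:SCM}
If $\ell$ is pretty good for $G$, then $\Comm_\fg$ is irreducible of dimension $\dim G+r$, and every Koszul homology module of the commutator map is MCM. In particular, $\Comm_\fg$ is Cohen--Macaulay.
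\end{cor}
\begin{proof}
These statements hold for basic groups by Theorems \ref{thm:known}(2) and \ref{thm:basic}. They pass to products by the K\"unneth formula. They are unaffected by separable isogenies, and by adding or removing a torus factor. Apply Lemma \ref{lem:reduction}.
\end{proof}

\section{Normality}\label{sec:normal}

\subsection{The Lie algebra setting}
Let $\ell$ be pretty good for $G$. For a Levi subgroup $L$, let $r_L$ be its semisimple rank. Let $\fz_L\subseteq\ft$ be the common kernel of its roots, which has dimension $r-r_L$. Let $\cN_L$ be the variety of commuting pairs of nilpotent elements of $\fl$.

\begin{lemma}\label{lem:strata}
Every point of $\Comm_\fg$ is conjugate to a pair $(z_1+n_1,z_2+n_2)$ such that, for some Levi subgroup $L$, the elements $z_1,z_2\in\fz_L$ have joint centralizer $\fl$ and $(n_1,n_2)\in\cN_L$. Such a point is smooth if $r_L=0$, or if $r_L=1$ and $(n_1,n_2)\neq(0,0)$. Moreover, $\dim\cN_L\le\dim L_\der$.
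\end{lemma}
\begin{proof}
The roots vanishing on a subset of $\ft$ form a Levi subsystem, by the definition of a pretty good prime. The first assertion thus follows from the Jordan decomposition.

The joint centralizer of the pair is $\fl_{n_1,n_2}$. When $r_L=1$, every non-zero nilpotent element of $\fl$ is regular. So the second assertion follows from Lemma \ref{lem:smooth}.

There are finitely many nilpotent orbits in $\fl$, and the orbit of $n_1$ has dimension $\dim L-\dim\fl_{n_1}$ \cite[\S2]{Jan}. The nilpotent elements of $\fl_{n_1}$ form a closed cone which meets $\fz_L$ only at the origin. This cone has codimension at least $\dim\fz_L$, which gives the last assertion.
\end{proof}

\begin{cor}\label{cor:Lie}
If $\ell$ is pretty good for $G$, then $\Comm_\fg$ is integral, normal and Cohen--Macaulay.
\end{cor}
\begin{proof}
The points attached to $L$ in Lemma \ref{lem:strata} form a set of dimension at most
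\[
\dim G/L+2(r-r_L)+\dim L_\der=\dim G+r-r_L.
\]
When $r_L=1$, those with $n_1=n_2=0$ form a set of dimension at most $\dim G+r-4$. So $\Comm_\fg$ is smooth in codimension one. Conclude by Corollary \ref{cor:SCM} and Serre's criterion.
\end{proof}

\begin{cor}\label{cor:Z}
Let $G$ be a split reductive group over $\ZZ$, and let $N$ be the product of the primes which are not pretty good for it. Over $\ZZ[1/N]$, the scheme $\Comm_\fg$ is flat, with geometrically integral, normal, Cohen--Macaulay fibers. Its total space is integral, normal and Cohen--Macaulay. For $G=\GL_n$ one has $N=1$.
\end{cor}
\begin{proof}
It suffices to prove flatness. Let $A$ be the graded coordinate ring and $J$ its $\ZZ$-torsion ideal. Fix $\ell\nmid N$. The ring $A/\ell$ is a domain of dimension $\dim G+r$. Its quotient $(A/J)/\ell$ has the same Hilbert function as $A\otimes\QQ$, and so has the same dimension. Hence $A/\ell=(A/J)/\ell$, which means that $J=\ell J$. Each graded piece of $J$ is finite, so $J$ has no $\ell$-torsion.
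\end{proof}

\subsection{The group setting}

\begin{thm}\label{thm:group}
If $\ell$ is pretty good for $G$, then $\Comm_G$ is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
We first treat the point $(1,1)$. Both properties can be tested on the completed local ring. This ring is unchanged by separable isogenies, and a torus factor only adds formal variables. By Lemma \ref{lem:reduction} we may therefore assume that $G$ is a product of basic groups, and so has a quasi-logarithm. Let $g,h$ be points of $G$ over an Artinian local ring which reduce to $1$. By equivariance of $\lg$ and by \eqref{eq:log},
\[
ghg^{-1}=h\iff\Ad_g\lg(h)=\lg(h)\iff[\lg(h),\lg(g)]=0.
\]
So $\lg\times\lg$ identifies the completion of $\Comm_G$ at $(1,1)$ with that of $\Comm_\fg$ at $(0,0)$. Corollary \ref{cor:Lie} applies.

The locus where $\Comm_G$ is normal and Cohen--Macaulay is open and stable under conjugation. Two commuting unipotent elements lie in a common Borel subgroup \cite[\S30.4]{Hum}, so a cocharacter contracts them to $(1,1)$. Hence this locus contains all unipotent pairs.

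Now take any commuting pair, with Jordan decompositions $g=su$ and $h=tv$. Let $D$ be the diagonalizable group generated by $s$ and $t$. Let $M'$ be its centralizer in $G$, and let $M$ be the identity component of $M'$, which is reductive. For a closed subgroup scheme $H\subseteq M$, the centralizer of $H$ in $M$ is open in the centralizer of $DH$ in $G$. So $\ell$ is pretty good for $M$, by criterion (b) of Section \ref{sec:prelim}.

We claim that $u,v\in M$. There is a $G$-equivariant isomorphism between the unipotent variety and the nilpotent cone, by \cite[III.3.12]{SS}, \cite[\S9.3]{BaR} and Lemma \ref{lem:reduction}. Under this isomorphism, the line through the image of $u$ gives a connected subset of $M'$ containing $1$ and $u$. The same holds for $v$, which proves the claim.

Thus $\Comm_{M'}$ is normal and Cohen--Macaulay at $(u,v)$. Translating by the central elements $s$ and $t$, we get the same at $(g,h)$. The stack $\Comm_G/G$ is the classical truncation of the derived stack of $G$-local systems on $S^1\times S^1$. The tangent complex of the latter at $(g,h)$ is the Koszul complex of $(\Ad_g-1,\Ad_h-1)$ on $\fg$. The corresponding complex for $\fg/\fg^D$ is acyclic. Hence $\Comm_{M'}/M'\to\Comm_G/G$ is \'etale at $(g,h)$, and the theorem follows.
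\end{proof}

\subsection{Good primes}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose first that $\ell\nmid|\pi_1(G_\der)|$. Let $G^+=(G\times T)/Z(G)$, where the scheme-theoretic center is embedded antidiagonally. This group contains $G$, has the same derived group, and has a torus as its center. So $\ell$ is pretty good for $G^+$ by criterion (a). Put $d=\dim G^+/G$. Then $\Comm_\fg$ is cut out by $2d$ linear equations in the Cohen--Macaulay scheme $\Comm_{\fg^+}$, which has dimension $\dim G+r+2d$.

Apply Lemma \ref{lem:strata} to $G^+$. Let $L^+$ be a Levi subgroup, and put $L=L^+\cap G$. Since $\fg$ contains all nilpotent elements of $\fg^+$, a pair attached to $L^+$ lies in $\fg^2$ exactly when $z_1,z_2\in\fz_{L^+}\cap\ft$. This space has dimension $r-r_L+\delta_L$, where $\delta_L$ is the rank of the $\ell$-torsion of $X^*(T)/\ZZ\Phi_L$. So these pairs form a set of dimension at most
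\[
\dim G+r-(r_L-2\delta_L).
\]
The torsion of $X^*(T)/\ZZ\Phi_L$ embeds in the quotient of the weight lattice of $\Phi_L$ by its root lattice. As $\ell\geq5$, it follows that $\delta_L$ is at most the number of components of $\Phi_L$ of type $A_{m-1}$ with $\ell\mid m$. Hence $r_L\geq4\delta_L$. We conclude that $\dim\Comm_\fg\le\dim G+r$. The $2d$ equations therefore form a regular sequence, and $\Comm_\fg$ is Cohen--Macaulay.

The same estimate shows that, away from codimension two, we have $\delta_L=0$ and $r_L\le1$, with $(n_1,n_2)\neq(0,0)$ if $r_L=1$. At such a point $\Comm_{\fg^+}$ is smooth, and $\fz_{L^+}\to\fg^+/\fg$ is onto. Translating the pair by $\fz_{L^+}^2$ shows that the $2d$ equations have independent differentials. So $\Comm_\fg$ is smooth in codimension one, and hence normal.

Conversely, suppose that $\ell\mid|\pi_1(G_\der)|$. We adapt the example of \cite{Rom}. Choose a central extension $G^\sharp\to G$ by a torus such that $G^\sharp_\der$ is simply connected. Taking the bracket of lifts defines a bilinear map $\kappa\colon\fg\times\fg\to\fg^\sharp$. It vanishes on the non-empty open subset of $\Comm_\fg$ where $x$ is regular semisimple.

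The kernel of $\operatorname{Lie}(G^\sharp_\der)\to\fg$ contains an element $z\neq0$. As $\ell\geq5$, it is a sum of scalar matrices in factors $\mathfrak{sl}_m$ with $\ell\mid m$. In such a factor, the identity is the commutator of the nilpotent operators $d/dt$ and $t$ on $(k[t]/t^\ell)^{m/\ell}$. So $z=\kappa(x,y)$ for some $(x,y)\in\Comm_\fg$. Thus $\Comm_\fg$ is reducible. Being a cone, it is connected, so it is not normal.
\end{proof}

\begin{rmk}\label{rmk:sl3}
Let $\ell=3$ and $\fg=\mathfrak{sl}_3$. The commuting pairs of matrices, each a scalar plus a nilpotent, form a closed subset of dimension $2+8=10$. The open subset where $x$ is regular semisimple also has dimension $10$, and the two are disjoint. So $\Comm_\fg$ is reducible and not normal, although $3$ is good and $\SL_3$ is simply connected.
\end{rmk}

\appendix
\section{A summand of a Bott--Samelson functor}

Let $G$ be basic, and let $Q$ be a parabolic subgroup with Levi factor $L$. Let $w_L=s_1\cdots s_m$ be a reduced expression for the longest element of $W_L$. The following statement, used in Corollary \ref{cor:generator}, is a geometric form of a familiar splitting of Soergel bimodules.

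\begin{prop}\label{prop:split}
The functor $\pi_Q^*\pi_{Q*}$ on $\Coh(\tg)$ is a direct summand of $\Xi_{s_1}\cdots\Xi_{s_m}$.
\end{prop}
\begin{proof}
Form the derived fiber products
\[
\St=\tg\times^L_{\tg_Q}\tg,\qquad
\BS=\tg\times^L_{\tg_{s_1}}\tg\times^L_{\tg_{s_2}}\cdots\times^L_{\tg_{s_m}}\tg.
\]
Let $\rho\colon\BS\to\St$ retain the first and last factors, and let $p,p'\colon\St\to\tg$ be the two projections. By base change and the projection formula,
\[
\pi_Q^*\pi_{Q*}F\simeq p_*p'^*F,\qquad
\Xi_{s_1}\cdots\Xi_{s_m}F\simeq p_*(p'^*F\otimes\rho_*\cO_\BS).
\]
So it suffices to find a retraction of $\cO_\St\to\rho_*\cO_\BS$.

By \eqref{eq:shriek} and base change, $p^!\cO_{\tg}\simeq\cO_\St$. Therefore
\[
\Hom_\St(M,\cO_\St)\simeq\Hom_{\tg}(p_*M,\cO_{\tg})
\]
naturally in $M$. It is thus enough to show that $p_*\cO_\St\to p_*\rho_*\cO_\BS$ is a split injection. By Lemma \ref{lem:GS}, this map is obtained by applying $\cO_{\tg}\otimes_R-$ to the following map of finite free left $R$-modules:
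\begin{equation}\label{eq:bimod}
R\otimes_{R^{W_L}}R\longrightarrow R\otimes_{R^{s_1}}R\otimes_{R^{s_2}}\cdots\otimes_{R^{s_m}}R,\qquad
f\otimes f'\mapsto f\otimes1\otimes\cdots\otimes1\otimes f'.
\end{equation}

For $h\in R$, consider the left $R$-linear form on the target given by
\[
f_0\otimes\cdots\otimes f_m\longmapsto f_0\,\partial_{s_1}\bigl(f_1\,\partial_{s_2}(\cdots\partial_{s_m}(f_mh)\cdots)\bigr).
\]
Its restriction to the source is $f\otimes f'\mapsto f\,\partial_{w_L}(f'h)$. By Theorem \ref{thm:known}(4) applied to $L$, these restrictions generate the $R$-dual of the source. So the dual of \eqref{eq:bimod} is surjective, and \eqref{eq:bimod} is a split injection.
\end{proof}

\end{document}
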